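\documentclass{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{MainThm}{Theorem}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}[Prop]{Definition}
\newtheorem*{Question}{Question}
\theoremstyle{remark}
\newtheorem{Sit}[Prop]{Situation}
\newtheorem{Rmk}[Prop]{Remark}
\newtheorem*{Notation}{Notation}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\td}{td}

\title{Tate-Shafarevich twists and the genus of multisections}
\author{Claude}
\date{Autonomous unpublished manuscript}

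\begin{document}

\begin{abstract}
In this paper, we prove a lower bound for the genus of the multisections of a torsor under an ordinary abelian variety over a function field of positive characteristic. The bound is linear in the transcendence degree of the torsor as a point of the Tate-Shafarevich scheme. It allows multisections of any degree, separable or not, and it is attained for Frobenius pullbacks of elliptic curves. As a consequence, we decide whether the unirationality of an elliptic surface with a section passes to all its Tate-Shafarevich twists, for every such surface other than a K3 surface. The excluded case is equivalent to Artin's unirationality conjecture.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

\subsection{Aim of the paper}

Let $k$ be an algebraically closed field of characteristic $p > 0$ and $C$ a smooth projective connected curve over $k$ with function field $K$. Let $A$ be an abelian variety over $K$ with N\'eron model $\cA$. The group $H^{1}(C, \cA)$ classifies the torsors under $A$ that are locally trivial on $C$. In characteristic $p$, such torsors can move in algebraic families. Artin \cite{Art74} studied these families for supersingular elliptic K3 surfaces. For general $A$, Suzuki \cite{Suz20} showed that the torsors form a perfect group scheme with unipotent identity component, the \emph{Tate-Shafarevich scheme}. Over a finite constant field, its dimension is an Iwasawa $\mu$-invariant \cite{LLSTT21}.

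In this paper, we show that a torsor depending on many parameters cannot be split by a curve of small genus. In particular, a torsor under an ordinary elliptic curve that has a rational multisection depends on at most one parameter.

Our motivation is the following problem. Let $J \to \PP^{1}$ be an elliptic surface with a section. By a \emph{twist} of $J$, we mean the relatively minimal model of a locally trivial torsor under its generic fiber, over an algebraically closed extension of $k$.

\begin{Question}
If $J$ is unirational, are all its twists unirational?
\end{Question}

These twists have the same fibers as $J$. They are simply connected, and supersingular in the sense that $\rho = b_{2}$. Hence Shioda's unirationality conjecture \cite{Shi77} predicts a positive answer. That conjecture is false in general by Church \cite{Chu25}, but his product-quotient surfaces of general type do not bear on the Question. See \cite{Klo26} for a recent study of supersingular elliptic surfaces of product-quotient type.

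Earlier work on the Question concerns K3 surfaces. Liedtke \cite{Lie15} proposed to answer it by finding purely inseparable multisections. Bragg-Lieblich \cite{BrL22} showed that such multisections need not exist; their theorem is the closest precedent for ours. Zou \cite{Zou26} recently proved that supersingular K3 surfaces of Artin invariant at most $9$ are unirational, using rational multisections that exist along the whole one-parameter family of twists. By his theorem, the Question for K3 surfaces is equivalent to Artin's conjecture that all supersingular K3 surfaces are unirational.

We answer the Question for every $J$ that is not a K3 surface. For $p_{g}(J) \ge 2$, the answer is negative whenever the generic fiber is ordinary. In fact the generic twist then has no rational multisection at all. The families of twists with rational multisections used in \cite{Zou26} thus have the largest dimension possible for an ordinary generic fiber.

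\subsection{Main results}

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$, and write $K_{\Omega}$ for the function field of $C_{\Omega}$. Let $V \subset C$ be a dense open subscheme. The group $H^{1}(V_{\Omega}, \cA)$ is the subgroup of $H^{1}(K_{\Omega}, A)$ consisting of the classes that are \'etale locally trivial on $V_{\Omega}$. We attach two numbers to $\alpha \in H^{1}(V_{\Omega}, \cA)$.

The \emph{splitting genus} $\gamma(\alpha)$ is the least genus of a finite extension $L / K_{\Omega}$ over which $\alpha$ vanishes. We do not require $L / K_{\Omega}$ to be separable. Equivalently, $\gamma(\alpha)$ is the least geometric genus of a multisection of a proper model of the torsor.

The \emph{transcendence degree} $\td(\alpha)$ is the least transcendence degree over $k$ of an algebraically closed intermediate field $k'$ such that the orbit of $\alpha$ under $\Aut(\Omega / k')$ is finite. If $V = C$, then $\alpha$ is an $\Omega$-valued point of the Tate-Shafarevich scheme, and $\td(\alpha)$ is the dimension of its closure over $k$.

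\begin{MainThm} \label{main: bound}
Assume that $A$ is ordinary of dimension $d \ge 1$, and let $\alpha \in H^{1}(V_{\Omega}, \cA)$. Then $\td(\alpha)$ is finite. Suppose that $\td(\alpha) > d$ and set $h = \lceil \td(\alpha) / d \rceil$.
\begin{enumerate}
\item \label{item: general bound}
We have
\[
	\gamma(\alpha) \ge g(C) + \frac{(p - 1)(h + 1)}{2 p}.
\]
In particular, $\alpha$ has no rational multisection.
\item \label{item: toric bound}
If $A$ has purely toric reduction at some point of $V$, then
\[
	\gamma(\alpha) \ge g(C) + \frac{(p - 1)(h - 1)}{2}.
\]
\item \label{item: p torsion bound}
If $p \alpha = 0$, then in both statements $h$ may be replaced by the $h$-th positive integer prime to $p$.
\end{enumerate}
\end{MainThm}

The combination of \eqref{item: toric bound} and \eqref{item: p torsion bound} is sharp in every characteristic, for arbitrarily large values of $\td(\alpha)$:

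\begin{MainThm} \label{main: sharp}
Let $C = \PP^{1}$. Let $E_{0} / K$ be an everywhere semistable elliptic curve whose Hodge bundle has degree $e \ge 1$, and let $\cE$ be the N\'eron model of $E = E_{0}^{(p)}$. Then there is a class $\alpha \in H^{1}(\PP^{1}_{\Omega}, \cE)$ killed by $p$ such that
\[
	\td(\alpha) = (p - 1) e,
	\qquad
	\gamma(\alpha) = \frac{(p - 1)(p e - 2)}{2}.
\]
\end{MainThm}

For the application, let $J \to \PP^{1}$ be a relatively minimal elliptic surface over $k$ with a section and with $\chi(\cO_{J}) > 0$. Let $E$ be its generic fiber, with N\'eron model $\cE$. We call $E$ supersingular if it is not ordinary. For $\alpha \in H^{1}(\PP^{1}_{\Omega}, \cE)$, let $X_{\alpha} \to \PP^{1}_{\Omega}$ be the corresponding twist.

\begin{MainThm} \label{main: surfaces}
Assume that $\rho(J) = b_{2}(J)$.
\begin{enumerate}
\item \label{item: invariants}
Every $X_{\alpha}$ is simply connected, has no multiple fiber, and satisfies $\rho = b_{2}$ and $p_{g} = p_{g}(J)$. The largest value of $\td(\alpha)$ is $p_{g}(J)$.
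\item \label{item: not uniruled}
If $E$ is ordinary and $\td(\alpha) \ge 2$, then the only rational curves on $X_{\alpha}$ are the components of the singular fibers. In particular, $X_{\alpha}$ is not uniruled.
\item \label{item: multisection criterion}
All $X_{\alpha}$ have a rational multisection if and only if $p_{g}(J) \le 1$ or $E$ is supersingular.
\item \label{item: unirational criterion}
Suppose that $J$ is unirational and $p_{g}(J) \ne 1$. Then all $X_{\alpha}$ are unirational if and only if $p_{g}(J) = 0$ or $E$ is supersingular.
\end{enumerate}
\end{MainThm}

A unirational elliptic surface with a section has base $\PP^{1}$ and positive $\chi(\cO)$, and it satisfies $\rho = b_{2}$ by \cite{Shi74}. It is a K3 surface exactly when $p_{g} = 1$. Hence \eqref{item: unirational criterion} is the announced answer to the Question. The negative case occurs in every characteristic; see Rmk.\ \ref{rmk: examples}. Statement \eqref{item: invariants} only assembles known facts, and the new input for the other three is Thm.\ \ref{main: bound}.

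\subsection{Remarks and organization}

We do not settle Artin's conjecture. Twists of a K3 surface have $\td(\alpha) \le 1$, so Thm.\ \ref{main: bound} does not apply to them. Our method also needs transcendental parameters, and it says nothing about an individual twist defined over $\overline{\F}_{p}$.

The ordinarity assumption in Thm.\ \ref{main: bound} cannot be dropped. If $A$ has $p$-rank zero, then every torsor of $p$-power order is split by a purely inseparable extension, which has the same genus as $C$.

The proof is by degeneration. We let a suitable parameter of $\alpha$ tend to infinity for a valuation of $\Omega$. On a small disc in $C_{\Omega}$, the \'etale part of $\alpha$ then reduces to a cyclic covering of the affine line with large conductor, and every curve that splits $\alpha$ must account for the genus of this covering. Only residue fields of valuations are compared, so inseparability does no harm. Several ingredients are familiar. Degeneration is a standard way to exclude rational curves (see for example \cite{Kol95}). The passage to the \'etale part is the first step of the $p$-descent of Voloch \cite{Vol90} and Ulmer \cite{Ulm91}. Coverings of the affine line that appear over small discs are known from the reduction of $p$-coverings, as in Raynaud \cite{Ray90}.

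In \S \ref{sec: etale part}, we replace $\alpha$ by an Artin-Schreier-Witt class with the same transcendence degree. In \S \ref{sec: normal form}, we put such classes in a normal form and choose the degeneration. Thm.\ \ref{main: bound} is proved in \S \ref{sec: lower bound}, Thm.\ \ref{main: sharp} in \S \ref{sec: sharpness} and Thm.\ \ref{main: surfaces} in \S \ref{sec: surfaces}.

\begin{Notation}
Cohomology is taken in the fppf topology; for smooth coefficients it agrees with \'etale cohomology. The genus of a curve or of a function field in one variable over an algebraically closed field is denoted by $g(\,\cdot\,)$. The genus does not decrease in a finite extension of such function fields. Rational curves and multisections are integral but may be singular. For a ring $S$ of characteristic $p$, we write $W_{n}(S)$ for the Witt vectors of length $n$, $[a]$ for the Teichm\"uller lift of $a \in S$, and $\varphi$ for the Frobenius. We use the Artin-Schreier-Witt isomorphism $H^{1}(S, \Z / p^{n}) = W_{n}(S) / (\varphi - 1) W_{n}(S)$. Absolute values are non-archimedean and real-valued, and $\cO_{F}$ is the valuation ring of a valued field $F$. The pullback of $\cA$ to $C_{\Omega}$ is the N\'eron model of $A$ over $K_{\Omega}$ \cite[7.2]{BLR90}, and we denote it by the same letter.
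\end{Notation}


\section{The \'etale part of a torsor}
\label{sec: etale part}

The definition of $\td$ makes sense for an element of any set with an action of $\Aut(\Omega / k)$.

\begin{Prop} \label{prop: td}
An $\Aut(\Omega / k)$-equivariant map with finite fibers preserves $\td$. For an $\Omega$-valued point of a $k$-scheme of finite type or of its perfection, $\td$ is the transcendence degree of the residue field of the underlying point.
\end{Prop}

\begin{proof}
Under a map with finite fibers, an orbit is finite if and only if its image is finite. For the second statement, an element of $\Omega$ has finite orbit under $\Aut(\Omega / k')$ if and only if it belongs to the algebraically closed field $k'$.
\end{proof}

\begin{Prop} \label{prop: prime to p}
Let $\alpha \in H^{1}(V_{\Omega}, \cA)$ and let $l$ be a positive integer prime to $p$. Then $\td(l \alpha) = \td(\alpha)$ and $\gamma(l \alpha) \le \gamma(\alpha)$.
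\end{Prop}

\begin{proof}
The inequality is clear. Shrinking $V$ changes neither invariant, so we may assume that $\cA$ is an abelian scheme over $V$. The kernel of $l$ on $H^{1}(V_{\Omega}, \cA)$ is then a quotient of the finite group $H^{1}(V_{\Omega}, \cA[l])$. Apply Prop.\ \ref{prop: td}.
\end{proof}

The group $H^{1}(K_{\Omega}, A)$ is torsion, and an ordinary $A$ has good ordinary reduction at almost all points. After multiplying $\alpha$ by an integer prime to $p$ and shrinking $V$, it is therefore enough to prove Thm.\ \ref{main: bound} in the following setting, which we keep until the end of \S \ref{sec: lower bound}.

\begin{Sit} \label{sit: main} \leavevmode
\begin{itemize}
\item
$A$ is ordinary of dimension $d$, the curve $V$ is affine, and $\alpha \in H^{1}(V_{\Omega}, \cA)$ is killed by $p^{n}$ with $n \ge 1$.
\item
$x \in V$ is a closed point with uniformizer $u \in K$. At $x$, the reduction of $A$ is either good ordinary (the \emph{good case}) or purely toric (the \emph{toric case}).
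\item
$V_{0} = V$ in the good case and $V_{0} = V \setminus \{x\}$ in the toric case. The restriction of $\cA$ to $V_{0}$ is an ordinary abelian scheme.
\item
$0 \to G \to \cA[p^{n}] \to N \to 0$ is the exact sequence over $V_{0}$ with $G$ of multiplicative type and $N$ \'etale.
\end{itemize}
\end{Sit}

For a field $F$ containing $K$, let
\[
	\delta \colon A(F) \to H^{1}(F, A[p^{n}]) \to H^{1}(F, N)
\]
be the Kummer map followed by the projection to $N$. We identify the completion of $K$ at $x$ with $k((u))$.

\begin{Prop} \label{prop: toric Kummer}
In the toric case, $N$ extends to a finite \'etale group scheme over $V$, and $\delta$ is zero for every complete valued extension $F$ of $k((u))$.
\end{Prop}

\begin{proof}
Over $k((u))$, we have the rigid uniformization $A = T / Y$ by a torus $T$ and a lattice $Y$ \cite{BL91}. Both are split, since $k$ is algebraically closed. The group of points of $T$ over a perfect field of characteristic $p$ is uniquely $p$-divisible. Hence the group of geometric points of $A[p^{n}]$ is $p^{-n} Y / Y$, with trivial Galois action. This proves the first statement.

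We have $A(F) = T(F) / Y$ because $H^{1}(F, Y) = 0$. Thus every point of $A(F)$ becomes divisible by $p^{n}$ over the perfect closure of $F$. Passing to the perfect closure does not change $H^{1}(F, N)$, so $\delta = 0$.
\end{proof}

In both cases, choose a connected finite \'etale Galois covering $V' \to V$ and an isomorphism $N \cong (\Z / p^{n})^{d}$ over $V'$. Let $K'_{\Omega}$ be the function field of $V'_{\Omega}$.

\begin{Prop} \label{prop: etale part}
There is a class
\[
	\psi = (\psi_{1}, \dots, \psi_{d}) \in H^{1}(V'_{\Omega}, N) = H^{1}(V'_{\Omega}, \Z / p^{n})^{d}
\]
with $\td(\psi) = \td(\alpha)$ and the following property. If $F$ is a field containing $K'_{\Omega}$ over which $\alpha$ vanishes, then the restriction of $\psi$ to $F$ lies in $\delta(A(F))$.
\end{Prop}

\begin{proof}
Let $V_{0}' \subset V'$ be the inverse image of $V_{0}$. Consider the equivariant homomorphisms
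\begin{gather*}
	a \colon H^{1}(V_{0, \Omega}, \cA[p^{n}]) \to H^{1}(V_{0, \Omega}, \cA)[p^{n}],
	\\
	b \colon H^{1}(V_{0, \Omega}, \cA[p^{n}]) \to H^{1}(V_{0, \Omega}, N) \to H^{1}(V'_{0, \Omega}, N).
\end{gather*}
The map $a$ is surjective with kernel $A(K_{\Omega}) / p^{n}$. By the Lang-N\'eron theorem \cite[Thm.\ 7.1]{Con06}, the group $A(K_{\Omega})$ is an extension of a finitely generated group by a divisible group. Hence this kernel is finite.

We show that $b$ also has finite kernel. Its second factor has finite kernel by the Hochschild-Serre spectral sequence. The kernel of its first factor is a quotient of $H^{1}(V_{0, \Omega}, G)$. Let $V'' \to V_{0}$ be a connected finite \'etale Galois covering over which $G \cong \mu_{p^{n}}^{d}$. Since $G(V''_{\Omega}) = 0$, the group $H^{1}(V_{0, \Omega}, G)$ injects into $H^{1}(V''_{\Omega}, \mu_{p^{n}})^{d}$. The latter is finite, because $\cO(V''_{\Omega})^{\times} / p^{n}$ and $\Pic(V''_{\Omega})[p^{n}]$ are finite.

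Choose $\xi$ with $a(\xi) = \alpha$ and set $\psi = b(\xi)$. Then $\td(\psi) = \td(\xi) = \td(\alpha)$ by Prop.\ \ref{prop: td}. If $\alpha$ vanishes over $F$, then $\xi$ restricts to the Kummer class of a point of $A(F)$, so $\psi$ restricts to an element of $\delta(A(F))$.

It remains to extend $\psi$ to $V'_{\Omega}$ in the toric case. The completion of $K'_{\Omega}$ at any point above $x$ is $\Omega((u))$. The class $\alpha$ vanishes over this field since $x \in V$, and hence so does $\psi$ by Prop.\ \ref{prop: toric Kummer}. Therefore $\psi$ lies in the subgroup $H^{1}(V'_{\Omega}, N)$ of $H^{1}(V'_{0, \Omega}, N)$.
\end{proof}


\section{Normal forms and degeneration of Artin-Schreier-Witt classes}
\label{sec: normal form}

Fix a point $x' \in V'$ above $x$. Its completed local ring is $k[[u]]$. Let $I \subset \cO(V')$ be its ideal and $\ord$ the order of vanishing at $x'$. For $0 \ne f \in I$, let $m(f)$ be the prime-to-$p$ part of the positive integer $\ord(f)$. The ideal $I$ is a left module over the twisted polynomial ring $k[\varphi]$, where $\varphi f = f^{p}$.

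\begin{Def}
A finite family $e_{1}, \dots, e_{r}$ of non-zero elements of $I$ is \emph{adapted} if the integers $m(e_{1}), \dots, m(e_{r})$ are distinct.
\end{Def}

\begin{Prop} \label{prop: adapted}
Let $f_{1}, \dots, f_{q} \in I$. Any adapted family can be enlarged to an adapted family $e_{1}, \dots, e_{r}$ such that, for each $i$, there is a non-zero $Q_{i} \in k[\varphi]$ with $Q_{i} f_{i} \in \sum_{j} k[\varphi] e_{j}$.
\end{Prop}

\begin{proof}
Let $P \subset I$ be the $k[\varphi]$-submodule generated by the $f_{i}$ and the given family. An adapted family is linearly independent over $k[\varphi]$, since the functions $e_{j}^{p^{b}}$ have distinct orders. As $k[\varphi]$ is a noetherian domain and $P$ is finitely generated, the size of an adapted family in $P$ is bounded. Enlarge the given family to a maximal adapted family $e_{1}, \dots, e_{r}$ in $P$. Then every non-zero element of $P$ has order of the form $m(e_{j}) p^{b}$.

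Let $f \in P$, and suppose that $f, e_{1}, \dots, e_{r}$ are linearly independent over $k[\varphi]$. Let $Z$ be an effective divisor on the smooth compactification of $V'$ that bounds the poles of these $r + 1$ functions. For $a \ge 0$, let $P_{a}$ be the $k$-span of their $p^{b}$-th powers with $0 \le b \le a$. It has dimension $(r + 1)(a + 1)$, so its non-zero elements have that many distinct orders. These elements have poles bounded by $p^{a} Z$, so their orders are at most $p^{a} \deg Z$. Counting the integers $m(e_{j}) p^{b}$ in this range, we get
\[
	(r + 1)(a + 1) \le r (a + 1 + \log_{p} \deg Z).
\]
This is false for large $a$. Hence there is a non-trivial relation among $f, e_{1}, \dots, e_{r}$. The coefficient of $f$ in it is non-zero because the $e_{j}$ are independent.
\end{proof}

\begin{Prop} \label{prop: normal form}
There are an adapted family $e_{1}, \dots, e_{r}$ and elements $t_{a i j} \in \Omega$ such that
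\begin{equation} \label{eq: normal form}
	\psi_{a} = \sum_{i = 0}^{n - 1} \sum_{j = 1}^{r} p^{i} [t_{a i j} e_{j}]
	\quad \text{in } H^{1}(V'_{\Omega}, \Z / p^{n})
\end{equation}
for $a = 1, \dots, d$. In particular, $\td(\psi)$ is finite.
\end{Prop}

\begin{proof}
Set $S = \cO(V') \otimes_{k} \Omega$. We first claim that, given a class in $S / (\varphi - 1) S$ and an adapted family, we can enlarge the family so that the class is represented by $\sum_{j} t_{j} e_{j}$ with $t_{j} \in \Omega$. Constants lie in $(\varphi - 1) S$, so the class is represented by $\sum_{i} c_{i} f_{i}$ with $c_{i} \in \Omega$ and $f_{i} \in I$. Enlarge the family as in Prop.\ \ref{prop: adapted} and write $Q_{i} f_{i} = \sum_{j} Q_{i j} e_{j}$. For $Q = \sum_{b} q_{b} \varphi^{b} \in k[\varphi]$, $f \in I$ and $t \in \Omega$, we have
\[
	t \cdot Q f \equiv Q^{\ast}(t) f \pmod{(\varphi - 1) S},
	\qquad
	Q^{\ast}(t) := \sum_{b} (t q_{b})^{1 / p^{b}}.
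\]
If $Q \ne 0$, then $Q^{\ast} \colon \Omega \to \Omega$ is surjective, since a suitable $p$-power of $Q^{\ast}(t)$ is a non-constant polynomial in $t$. Choose $s_{i}$ with $Q_{i}^{\ast}(s_{i}) = c_{i}$. Then $c_{i} f_{i} \equiv s_{i} \cdot Q_{i} f_{i} \equiv \sum_{j} Q_{i j}^{\ast}(s_{i}) e_{j}$, which proves the claim.

Now set $H = W_{n}(S) / (\varphi - 1) W_{n}(S)$. As $\varphi$ acts trivially on $H$, the Verschiebung acts on it as multiplication by $p$. Hence $H / p H = S / (\varphi - 1) S$. By the claim, any element of $H$ can be written as $\sum_{j} [t_{j} e_{j}] + p \psi'$ with $\psi' \in H$, after enlarging a given adapted family. Applying this $n$ times to each of $\psi_{1}, \dots, \psi_{d}$ in turn gives \eqref{eq: normal form}. An automorphism of $\Omega / k$ fixing all the $t_{a i j}$ fixes $\psi$, so $\td(\psi)$ is finite.
\end{proof}

We next describe the valuations to be used. Let $|\cdot|$ be an absolute value on $\Omega$ that is trivial on $k$. Its residue field $\kappa$ is algebraically closed. Let $s \in \Omega$ satisfy $0 < |s| < 1$. Let $F$ be the completion of the rational function field $\Omega(z)$ for the Gauss norm; its residue field is $\kappa(z)$. The substitution $u = s z$ makes $F$ a complete valued extension of $k((u))$. Taylor expansion at $x'$ followed by this substitution is injective on $\cO(V'_{\Omega})$, since $V'_{\Omega}$ is integral. We obtain inclusions
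\begin{equation} \label{eq: fields}
	\Omega(z) = \Omega(u) \subset K_{\Omega} \subset K'_{\Omega} \subset F.
\end{equation}

For a non-zero class $\theta \in H^{1}(\Aff^{1}_{\kappa}, \Z / p^{n})$, regarded as a character, let $\sw(\theta) \ge 1$ be its Swan conductor at $z = \infty$. We recall the formula of Schmid and Witt (see \cite[\S 3]{KW18}). If $\theta$ is represented by a finite sum $\sum_{p \nmid m} c_{m} [z]^{m}$ with $m \ge 1$ and with $c_{m} \in W_{n}(\kappa)$ not all zero, then $\theta \ne 0$ and
\begin{equation} \label{eq: Swan}
	\sw(\theta) = \max \bigl\{ m p^{n - 1 - v_{p}(c_{m})} \bigm| c_{m} \ne 0 \bigr\}.
\end{equation}

\begin{Prop} \label{prop: degeneration}
Assume that $\td(\psi) > d$ and set $h = \lceil \td(\psi) / d \rceil$. Let $M = h$ if $n \ge 2$, and let $M$ be the $h$-th positive integer prime to $p$ if $n = 1$. Then $|\cdot|$ and $s$ can be chosen so that the restriction of $\psi$ to $F$ comes from $H^{1}(\cO_{F}, \Z / p^{n})^{d}$, and the reduction of one of its components is a non-zero class $\theta \in H^{1}(\Aff^{1}_{\kappa}, \Z / p^{n})$ with $\sw(\theta) \ge M$.
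\end{Prop}

\begin{proof}
Write $\psi$ as in \eqref{eq: normal form}, and set $r_{j} = \ord(e_{j})$ and $m_{j} = m(e_{j})$. Define the weight of an index $(a, i, j)$ to be $m_{j} p^{n - 1 - i}$. The weight determines $i$ and $j$ because the family is adapted. Hence each positive integer is the weight of at most $d$ indices. If $n = 1$, all weights are prime to $p$. In either case, at most $d (h - 1)$ indices have weight less than $M$.

Let $k_{1} \subset \Omega$ be the algebraic closure of the field generated over $k$ by the $t_{a i j}$ of weight less than $M$. Its transcendence degree is at most $d (h - 1) < \td(\psi)$. Hence $\psi$ is not fixed by $\Aut(\Omega / k_{1})$, and some $t = t_{a i j}$ is transcendental over $k_{1}$. Complete $t$ to a transcendence basis of $\Omega / k_{1}$. Take the $t^{-1}$-adic absolute value over the field generated by $k_{1}$ and the other basis elements, and extend it to $\Omega$. It is trivial on $k_{1}$, and $|t| > 1$. Choose $s \in \Omega$ with
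\[
	|s|^{-1} = \max_{a, i, j} |t_{a i j}|^{1 / r_{j}} > 1.
\]

The element $t_{a i j} e_{j}$ of $F$ has absolute value $|t_{a i j}| \, |s|^{r_{j}} \le 1$. Thus the Witt vectors in \eqref{eq: normal form} belong to $W_{n}(\cO_{F})$. Since $|s| < 1$, only the leading Taylor term of $e_{j}$ contributes to the reduction. Hence $t_{a i j} e_{j}$ reduces to $c_{a i j} z^{r_{j}}$ for some $c_{a i j} \in \kappa$, and $c_{a i j} \ne 0$ exactly when the maximum is attained at $(a, i, j)$. Such an index has $|t_{a i j}| > 1$, so its weight is at least $M$.

Fix $a$ such that some $c_{a i j}$ is non-zero, and let $\theta$ be the reduction of $\psi_{a}$. Write $r_{j} = m_{j} p^{b_{j}}$. Modulo $\varphi - 1$, we have
\[
	\theta
	= \sum_{i, j} p^{i} [c_{a i j} z^{r_{j}}]
	= \sum_{j} \Bigl( \sum_{i} p^{i} \bigl[ c_{a i j}^{1 / p^{b_{j}}} \bigr] \Bigr) [z]^{m_{j}}.
\]
The $m_{j}$ are distinct. By \eqref{eq: Swan}, the class $\theta$ is non-zero and $\sw(\theta)$ is the largest weight of an index $(a, i, j)$ with $c_{a i j} \ne 0$. Therefore $\sw(\theta) \ge M$.
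\end{proof}

\begin{Prop} \label{prop: genus of B}
Let $\theta \in H^{1}(\Aff^{1}_{\kappa}, \Z / p^{n})$ have order $p^{l} > 1$ and $\sw(\theta) \ge M$. Let $B \to \PP^{1}_{\kappa}$ be the smooth connected cyclic covering of degree $p^{l}$ defined by $\theta$. Then
\[
	g(B) \ge \frac{(p - 1)(M - 1)}{2},
	\qquad
	\frac{2 g(B) - 2}{p^{l}} \ge -2 + \frac{(p - 1)(M + 1)}{p}.
\]
\end{Prop}

\begin{proof}
The Hurwitz formula and the conductor-discriminant formula give
\[
	2 g(B) - 2 = -2 p^{l} + \sum_{i = 1}^{p^{l} - 1} (\sw(i \theta) + 1),
	\quad \text{that is,} \quad
	2 g(B) = \sum_{i = 1}^{p^{l} - 1} (\sw(i \theta) - 1).
\]
All the summands are non-negative. For the $(p - 1) p^{l - 1}$ values of $i$ prime to $p$, we have $\sw(i \theta) = \sw(\theta) \ge M$. Keeping only these summands gives both inequalities.
\end{proof}


\section{Reduction of multisections and the lower bound}
\label{sec: lower bound}

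We use the following genus inequality (\cite[Thm.\ 3.1]{GMP89}; it also follows from semistable reduction). Let $L$ be a function field in one variable over an algebraically closed valued field with residue field $\kappa$. Take finitely many distinct extensions of the valuation to $L$ whose residue fields $\kappa_{i}$ are transcendental over $\kappa$. Then
\begin{equation} \label{eq: genus inequality}
	g(L) \ge \sum_{i} g(\kappa_{i}).
\end{equation}

Assume that $\td(\alpha) > d$. Take $\psi$ as in Prop.\ \ref{prop: etale part}, then $M$, $|\cdot|$, $s$, $F$ and $\theta$ as in Prop.\ \ref{prop: degeneration}, and $B$ and $l$ as in Prop.\ \ref{prop: genus of B}. We have $M \ge 2$, so $g(B) \ge 1$.

Let $L / K_{\Omega}$ be a finite extension over which $\alpha$ vanishes. Let $F'$ be a composite field of $L$ and $F$ over $K_{\Omega}$. It is a finite extension of the complete field $F$, and its residue field $\kappa'$ is a finite extension of $\kappa(z)$. Let $D$ be the smooth projective curve over $\kappa$ with function field $\kappa'$.

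\begin{Prop} \label{prop: genus of L}
We have $g(L) \ge g(C) + g(D)$.
\end{Prop}

\begin{proof}
By \eqref{eq: fields}, the field $K_{\Omega}$ is dense in $F$. Hence $L$ is dense in $F'$, and the induced valuation of $L$ has residue field $\kappa'$. For this valuation we have $|u| < 1$.

The generic point of the special fiber of $C \times_{k} \cO_{\Omega}$ defines another valuation of $K_{\Omega}$, with $|u| = 1$ and with residue field the function field of $C_{\kappa}$. Any extension of it to $L$ has residue field of genus at least $g(C)$. Apply \eqref{eq: genus inequality} to these two valuations of $L$.
\end{proof}

\begin{Prop} \label{prop: theta on D}
The restriction of $\theta$ to $\kappa'$ is zero in the toric case. In the good case, it is unramified at every point of $D$.
\end{Prop}

\begin{proof}
The field $F'$ contains $K'_{\Omega}$, and $\alpha$ vanishes over it. By Prop.\ \ref{prop: etale part}, the restriction of $\psi$ to $F'$ is $\delta(P)$ for some $P \in A(F')$. By Prop.\ \ref{prop: degeneration}, it comes from $H^{1}(\cO_{F'}, N)$. The map $H^{1}(\cO_{F'}, N) \to H^{1}(F', N)$ is injective because $\cO_{F'}$ is normal. In the toric case, $\delta(P) = 0$ by Prop.\ \ref{prop: toric Kummer}, and the statement follows by reduction.

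In the good case, $\cA$ is an abelian scheme over $k[[u]]$, which maps to $\cO_{F'}$. Hence $P$ extends to a point of $\cA(\cO_{F'})$. Multiplication by $p^{n}$ induces a finite \'etale $N$-torsor $\cA / G \to \cA$, and its pullback along $P$ is the extension of $\delta(P)$ to $\cO_{F'}$. Since $|u| < 1$, the reduction of $P$ is a $\kappa'$-valued point of the fiber $\cA_{x}$, which is an abelian variety over $k$. This point extends to a morphism $D \to \cA_{x}$. The reduction of $\psi$ over $\kappa'$ is therefore the generic fiber of a finite \'etale $N$-torsor over the complete curve $D$. The same then holds for its component $\theta$.
\end{proof}

\begin{Prop} \label{prop: genus of D}
We have $g(D) \ge (p - 1)(M - 1) / 2$ in the toric case, and $g(D) \ge (p - 1)(M + 1) / (2 p)$ in the good case.
\end{Prop}

\begin{proof}
In the toric case, $D$ dominates $B$ by Prop.\ \ref{prop: theta on D}. Hence $g(D) \ge g(B)$, and we apply the first inequality of Prop.\ \ref{prop: genus of B}.

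In the good case, $\theta$ defines a connected finite \'etale covering $D' \to D$ of some degree $\nu \le p^{l}$, and $D'$ dominates $B$. Thus
\[
	\nu (2 g(D) - 2) = 2 g(D') - 2 \ge 2 g(B) - 2 \ge 0.
\]
It follows that $2 g(D) - 2 \ge (2 g(B) - 2) / p^{l}$, and we apply the second inequality of Prop.\ \ref{prop: genus of B}.
\end{proof}

We can now conclude the proof of Thm.\ \ref{main: bound}. The finiteness of $\td(\alpha)$ follows from Prop.\ \ref{prop: etale part} and \ref{prop: normal form}. We always have $M \ge h$. Prop.\ \ref{prop: genus of L} and \ref{prop: genus of D} give statement \eqref{item: general bound} if we take for $x$ any point of $V$ with good ordinary reduction, and statement \eqref{item: toric bound} if we take a point with toric reduction. If $p \alpha = 0$, we take $n = 1$ and obtain statement \eqref{item: p torsion bound}.


\section{Frobenius pullbacks and sharpness}
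\label{sec: sharpness}

In this section, $E_{0}$, $e$, $E$ and $\cE$ are as in Thm.\ \ref{main: sharp}. Let $\cE_{0}$ be the identity component of the N\'eron model of $E_{0}$, let $\omega \cong \cO(e)$ be its Hodge bundle, and let $H \in H^{0}(\PP^{1}, \omega^{p - 1})$ be its Hasse invariant. Since $e \ge 1$, the curves $E_{0}$ and $E$ have a place of multiplicative reduction. The section $H$ does not vanish at such places. In particular, both curves are ordinary.

Let $\Gamma$ be the Cartier dual of the kernel of the relative Frobenius of $\cE_{0}$. It is finite flat of order $p$ over $\PP^{1}$. By \cite[\S 1]{AM76}, there is an exact sequence of fppf sheaves
\begin{equation} \label{eq: resolution}
	0 \to \Gamma \to \omega \xrightarrow{\ \wp\ } \omega^{p} \to 0,
	\qquad
	\wp(y) = y^{p} - H y,
\end{equation}
where the line bundles are regarded as vector groups. Over the locus of good reduction, the Weil pairing identifies $\Gamma$ with the kernel of the Verschiebung $\cE \to \cE_{0}$. Near the remaining points $\Gamma$ is \'etale. Hence the N\'eron mapping property extends this identification to a homomorphism $\Gamma \to \cE$ over $\PP^{1}$.

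For $c \in H^{0}(\PP^{1}_{\Omega}, \omega^{p})$, let $B_{c}$ be the $\Gamma$-torsor $y^{p} - H y = c$, and let $\alpha_{c} \in H^{1}(\PP^{1}_{\Omega}, \cE)$ be the image of its class. We have $p \alpha_{c} = 0$.

\begin{Prop} \label{prop: td of alpha c}
For a suitable $c$, we have $\td(\alpha_{c}) = (p - 1) e$.
\end{Prop}

\begin{proof}
The map $\wp \colon H^{0}(\PP^{1}, \omega) \to H^{0}(\PP^{1}, \omega^{p})$ is a homomorphism of algebraic groups over $k$ with finite kernel. Its cokernel $U$ is an algebraic group of dimension $(p e + 1) - (e + 1) = (p - 1) e$. By \eqref{eq: resolution}, the group $U(\Omega)$ injects into $H^{1}(\PP^{1}_{\Omega}, \Gamma)$. This group in turn injects into $H^{1}(K_{\Omega}, \Gamma)$, since a rational section of a finite scheme over a smooth curve is regular. The kernel of $H^{1}(K_{\Omega}, \Gamma) \to H^{1}(K_{\Omega}, E)$ is the cokernel of the Verschiebung $E(K_{\Omega}) \to E_{0}(K_{\Omega})$. This is a quotient of the finite group $E_{0}(K_{\Omega}) / p$.

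Hence $c \mapsto \alpha_{c}$ induces an equivariant map on $U(\Omega)$ with finite fibers. By Prop.\ \ref{prop: td}, any $c$ lying over the generic point of $U$ has the required property.
\end{proof}

Thm.\ \ref{main: sharp} results from this and the next proposition.

\begin{Prop}
If $\td(\alpha_{c}) = (p - 1) e$, then $\gamma(\alpha_{c}) = (p - 1)(p e - 2) / 2$.
\end{Prop}

\begin{proof}
The $((p - 1) e)$-th positive integer prime to $p$ is $p e - 1$. If $(p - 1) e > 1$, the lower bound is therefore given by Thm.\ \ref{main: bound} \eqref{item: toric bound} and \eqref{item: p torsion bound}. If $(p - 1) e = 1$, the asserted value is zero and no lower bound is needed.

For the upper bound, note that $\alpha_{c} \ne 0$. The Galois group acts on the $p$ geometric points of the generic fiber of $B_{c}$ through a group of affine transformations of $\F_{p}$ with no fixed point. Such a group has order divisible by $p$ and is hence transitive. The generic fiber is \'etale and $B_{c}$ is flat over $\PP^{1}_{\Omega}$, so $B_{c}$ is an integral curve. Its function field splits $\alpha_{c}$. The pushforward of its structure sheaf is $\bigoplus_{i = 0}^{p - 1} \omega^{-i}$, so its arithmetic genus is
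\[
	1 - \sum_{i = 0}^{p - 1} (1 - i e) = \frac{(p - 1)(p e - 2)}{2}.
\]
This number bounds its geometric genus and hence $\gamma(\alpha_{c})$.
\end{proof}


\section{Twists of supersingular elliptic surfaces and unirationality}
\label{sec: surfaces}

Let $J$, $E$ and $\cE$ be as in Thm.\ \ref{main: surfaces}, so that $\rho(J) = b_{2}(J)$, and set $\chi = \chi(\cO_{J}) > 0$. For a relatively minimal elliptic surface $f \colon X \to \PP^{1}$ without multiple fibers, the canonical bundle formula \cite[Thm.\ 2]{BM77} reads
\begin{equation} \label{eq: canonical bundle}
	\omega_{X} \cong f^{\ast} \cO(\chi(\cO_{X}) - 2).
\end{equation}
In particular, $p_{g}(J) = \chi - 1$. The next two propositions give Thm.\ \ref{main: surfaces} \eqref{item: invariants}.

\begin{Prop} \label{prop: invariants of twists}
Every twist $X = X_{\alpha}$ has no multiple fiber, is simply connected, and satisfies $\chi(\cO_{X}) = \chi$, $p_{g}(X) = \chi - 1$ and $\rho(X) = b_{2}(X)$.
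\end{Prop}

\begin{proof}
Minimal regular models commute with \'etale base change. Hence $X$ and $J_{\Omega}$ are isomorphic \'etale locally on $\PP^{1}_{\Omega}$. Thus $X$ has \'etale local sections and no multiple fiber. The Euler number of an elliptic surface is a sum of local terms, so it is the same for $X$ and $J$. Noether's formula gives $\chi(\cO_{X}) = \chi$, and \eqref{eq: canonical bundle} gives $p_{g}(X) = \chi - 1$.

Let $X' \to X$ be a connected finite \'etale Galois covering of degree $\nu$, and let $X' \to C' \to \PP^{1}_{\Omega}$ be the Stein factorization. A section of $X$ over a strictly henselian local ring of $\PP^{1}_{\Omega}$ lifts to $X'$. Hence $C' \to \PP^{1}_{\Omega}$ is \'etale at some point of each fiber. The Galois group acts transitively on these fibers, so the map is \'etale and $C' = \PP^{1}_{\Omega}$. Therefore $X' \to \PP^{1}_{\Omega}$ is an elliptic surface with \'etale local sections. Its canonical bundle is the pullback of $\cO(\chi - 2)$, so it is relatively minimal. Comparing with \eqref{eq: canonical bundle} for $X'$, we get $\chi(\cO_{X'}) = \chi$. On the other hand, $\chi(\cO_{X'}) = \nu \chi$. Hence $\nu = 1$.

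It follows that $b_{1} = 0$ for both $X$ and $J$, and so $b_{2}(X) = b_{2}(J)$. Since $\Br(K_{\Omega}) = 0$, the group of degree zero divisor classes on the generic fiber of $X$ is $E(K_{\Omega})$. The Shioda-Tate formula gives
\[
	\rho(X) = 2 + \sum_{v} (n_{v} - 1) + \rank E(K_{\Omega}) = \rho(J_{\Omega}),
\]
where $n_{v}$ is the number of components of the fiber over $v$. Hence $\rho(X) = b_{2}(X)$.
\end{proof}

\begin{Prop} \label{prop: dimension}
The group $H^{1}(\PP^{1}_{\Omega}, \cE)$ is $p$-primary, and the largest value of $\td$ on it is $p_{g}(J)$.
\end{Prop}

\begin{proof}
This group is canonically isomorphic to $\Br(J_{\Omega})$ by \cite[\S 4]{Gro68}. For every $m \ge 1$, we have an equivariant exact sequence
\begin{equation} \label{eq: Kummer for J}
	0 \to \NS(J_{\Omega}) / m \to H^{2}(J_{\Omega}, \mu_{m}) \to \Br(J_{\Omega})[m] \to 0.
\end{equation}
Let $m = l$ be a prime different from $p$. The middle term has dimension $b_{2}$ over $\F_{l}$ because $J_{\Omega}$ is simply connected. The left term has dimension at least $\rho = b_{2}$. Hence $\Br(J_{\Omega})[l] = 0$.

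For the $p$-part, we use the following known facts about a smooth projective surface $J$ over $k$. By Milne \cite{Mil76}, the group $H^{2}(J_{\Omega}, \mu_{p^{n}})$ is, functorially in $\Omega$, the group of $\Omega$-valued points of the perfection of an algebraic group over $k$. For large $n$, the dimension of this group is the domino number $T^{0, 2}$ of Illusie-Raynaud \cite[IV, \S 3]{IR83}. By Crew's formula \cite{Cre85},
\[
	T^{0, 2} = \chi(\cO_{J}) - 1 + \frac{b_{1}(J)}{2} - \sum_{\lambda < 1} (1 - \lambda),
\]
where $\lambda$ runs through the slopes of the second crystalline cohomology, with multiplicities. In our case $b_{1} = 0$, and all slopes are $1$ since $\rho = b_{2}$. Thus $T^{0, 2} = \chi - 1$. The left term of \eqref{eq: Kummer for J} is finite, so the result follows from Prop.\ \ref{prop: td}.
\end{proof}

Thm.\ \ref{main: surfaces} \eqref{item: not uniruled} is the following statement.

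\begin{Prop} \label{prop: negative cases}
If $E$ is ordinary and $\td(\alpha) \ge 2$, then every rational curve on $X_{\alpha}$ is a component of a singular fiber, and $X_{\alpha}$ is not uniruled.
\end{Prop}

\begin{proof}
The function field of a curve on $X_{\alpha}$ that dominates $\PP^{1}_{\Omega}$ splits $\alpha$. It has positive genus by Thm.\ \ref{main: bound} \eqref{item: general bound}. Hence every rational curve lies in a fiber, and this fiber must be singular. There are only finitely many such curves, whereas a uniruled surface contains infinitely many rational curves.
\end{proof}

For K3 surfaces, the last part of the next proposition is found in \cite{BrL22} and \cite{Zou26}.

\begin{Prop} \label{prop: positive cases}
Let $X = X_{\alpha}$ be any twist.
\begin{enumerate}
\item
If $p_{g}(J) = 0$, then $X$ is rational and has a rational multisection.
\item
If $p_{g}(J) = 1$, then $X$ has a rational multisection.
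\item
If $E$ is supersingular, then $X$ has a rational multisection, and $X$ is unirational if $J$ is.
\end{enumerate}
\end{Prop}

\begin{proof}
If $p_{g}(J) = 0$, then $H^{1}(X, \cO_{X}) = 0$ and $H^{0}(X, \omega_{X}^{2}) = 0$ by Prop.\ \ref{prop: invariants of twists} and \eqref{eq: canonical bundle}. Hence $X$ is rational by Castelnuovo's criterion. It contains infinitely many rational curves, and only finitely many of them lie in fibers.

If $p_{g}(J) = 1$, then $X$ is a K3 surface. By the theorem of Bogomolov and Mumford, valid in any characteristic \cite{LL12}, a very ample divisor on $X$ is linearly equivalent to a sum of rational curves. One of these curves dominates $\PP^{1}_{\Omega}$.

If $E$ is supersingular, then multiplication by $p$ is bijective on its geometric points. The class $\alpha$ has $p$-power order by Prop.\ \ref{prop: dimension}, so it vanishes over the perfect closure of $K_{\Omega}$. Hence it vanishes over the rational function field $K_{\Omega}^{1 / q}$ for some power $q$ of $p$. This gives a rational multisection. It also shows that $\Omega(X)$ embeds over $\Omega$ into the function field of $E$ over $K_{\Omega}^{1 / q}$, which is contained in $\Omega(J)^{1 / q}$. If $\Omega(J) \subset \Omega(x_{1}, x_{2})$, then $\Omega(X)$ embeds into $\Omega(x_{1}^{1 / q}, x_{2}^{1 / q})$.
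\end{proof}

If $E$ is ordinary and $p_{g}(J) \ge 2$, then Prop.\ \ref{prop: dimension} provides a class with $\td(\alpha) \ge 2$. By Prop.\ \ref{prop: negative cases}, the corresponding twist has no rational multisection and is not unirational. The remaining cases of Thm.\ \ref{main: surfaces} \eqref{item: multisection criterion} and \eqref{item: unirational criterion} are covered by Prop.\ \ref{prop: positive cases}. This completes the proof of Thm.\ \ref{main: surfaces}.

\begin{Rmk} \label{rmk: examples}
Let $q > 24$ be a power of $p$, and let $J$ be the elliptic surface with generic fiber
\[
	y^{2} + x y = x^{3} + u^{q}
\]
over $k(u)$. It is dominated by the rational surface $y^{2} + x y = x^{3} + u$ through $(x, y) \mapsto (x^{q}, y^{q})$, so it is unirational. Its fiber at $u = 0$ has type $\mathrm{I}_{q}$. Hence the generic fiber is ordinary and $12 \chi \ge q$, which gives $p_{g}(J) \ge 2$. Take $\alpha$ with $\td(\alpha) = p_{g}(J)$. By Thm.\ \ref{main: bound} \eqref{item: toric bound}, every multisection of $X_{\alpha}$ has geometric genus at least
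\[
	\frac{(p - 1)(\chi - 2)}{2} \ge \frac{(p - 1)(q - 24)}{24}.
\]
Thus, in each characteristic, the least genus of a multisection is unbounded among the twists of unirational elliptic surfaces.
\end{Rmk}


\end{document}
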